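\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\def\le{\leqslant}\def\ge{\geqslant}
\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}\def\F{{\mathbb F}}
\def\cB{{\mathcal B}}\def\cC{{\mathcal C}}\def\cG{{\mathcal G}}
\def\cI{{\mathcal I}}\def\cL{{\mathcal L}}\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}\def\cV{{\mathcal V}}\def\cX{{\mathcal X}}
\def\ba{{\mathbf a}}\def\be{{\mathbf e}}\def\one{{\mathbf 1}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Nr}{\operatorname{N}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Quadratic forms in 6 and in 5 prime variables}
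\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an integral quadratic form of rank at least $5$. We prove the Hardy--Littlewood formula for the prime solutions of $f=t$ whenever at least six variables occur in $f$, and in particular for every form of rank at least $6$. For the remaining forms we prove a lower bound. It follows that the local to global principle for prime points holds for all regular forms in $n\ge5$ variables. It fails for $n=4$.
\end{abstract}

\maketitle

\section{Introduction}

Let $A=(a_{i,j})$ be a symmetric $n\times n$ matrix with integer entries, let $f(x)=x^TAx$, and let $t\in\Z$. The solutions of $f(x)=t$ in primes are counted by
\[N_{f,t}(X)=\sum_{\substack{1\le x_1,\ldots,x_n\le X\\ f(x)=t}}\Lambda(x_1)\cdots\Lambda(x_n).\]
With the singular series and the singular integral defined in \eqref{SI}, one expects that
\begin{equation}\label{HL}
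N_{f,t}(X)=\mathfrak S(f,t)\mathfrak I_{f,t}(X)+O(X^{n-2}\log^{-K}X)
\end{equation}
for every fixed $K$, as soon as $\rank(A)\ge5$.

For diagonal forms this goes back to Hua \cite{Hua}. Liu \cite{Liu} treated a class of forms in $10$ or more variables, and Zhao \cite{Zhao} proved \eqref{HL} for all forms of rank at least $9$. Green \cite{Green} reached generic forms in $8$ variables. Dobrowolski \cite{Dob} and Kowalska \cite{Kow} dealt with forms of small off-diagonal rank, and Pei \cite{Pei} has recently treated generic forms in $7$ variables. Our first result contains all of these non-diagonal cases.

\begin{theorem}\label{thm1}
Suppose that $\rank(A)\ge5$ and that at least six rows of $A$ are non-zero. Then \eqref{HL} holds for every $K>0$, with an implied constant depending only on $f$ and $K$. In particular, \eqref{HL} holds whenever $\rank(A)\ge6$.
\end{theorem}

Apart from absent variables, the only forms of rank at least $5$ that are left out are the regular forms in exactly five variables. We have not been able to prove \eqref{HL} for them, but we obtain the following lower bound.

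\begin{theorem}\label{thm2}
Suppose that $\rank(A)\ge5$, and let $\eta>0$. If $X\ge X_0(f,\eta)$ and $\mathfrak S(f,t)\mathfrak I_{f,t}(X)\ge\eta X^{n-2}$, then, with an absolute constant $C$,
\[N_{f,t}(X)\ge X^{n-2}\exp\big(-C(\log\log X)^2\big).\]
\end{theorem}

We say that there is no local obstruction if $f(x)=t$ has a solution in $(\Z_p^\times)^n$ for every prime $p$. Theorem \ref{thm2} gives the local to global principle proposed by Bourgain, Gamburd and Sarnak \cite{BGS} for quadrics in five or more variables.

\begin{corollary}\label{cor1}
Let $f$ be a regular form in $n\ge5$ variables having a real zero with all coordinates positive. Then the prime solutions of $f(x)=t$ are Zariski dense in this quadric if and only if there is no local obstruction.
\end{corollary}

The number $5$ is best possible, since the prime zeros of $x_1x_2-x_3x_4$ lie on two planes. For definite forms we obtain an extension of Hua's five squares theorem.

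\begin{corollary}\label{cor2}
Let $f$ be a positive definite form in $n\ge5$ variables. Then every sufficiently large $t$ with no local obstruction equals $f(p_1,\ldots,p_n)$ for some primes $p_1,\ldots,p_n$.
\end{corollary}

We use the circle method only to count integer points. The main task is to show that $\sum_{f(x)=t}h_1(x_1)\cdots h_n(x_n)$ is controlled by a Gowers norm of each $h_i$. Averaging over rational rotations of a ternary subspace, in the manner of Daboussi and K\'atai \cite{Katai}, removes some of the $h_i$ and duplicates the others (Section 4). In six variables this does not suffice, because a rotation introduces two new linear forms. A reflection introduces only one, but Cauchy's inequality does not produce reflections. In Section 5 we show that reflections can be used nevertheless. The argument there borrows the Kikuchi matrices of Wein, El Alaoui and Moore \cite{WEM}, and it uses high traces to treat divisibility by different primes as independent, as do Helfgott and Radziwi\l\l\ \cite{HR}.

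For Theorem \ref{thm2} we also use an idea from the paper of Green and Peluse \cite{GP} on four squares of primes, which is to restrict to solutions admitting unusually many plane rotations. That paper also describes related work of Sun and of Ding, Li, Liu, Sun and Zhao. This restriction is the reason why Theorem \ref{thm2} is only a lower bound.

\section{Notations}

Throughout, $\rank(A)\ge5$, $X$ is large, $L=\log X$ and $e(z)=e^{2\pi iz}$. The letters $c$ and $C$ denote small and large positive constants. We write $\be_1,\ldots,\be_n$ for the standard basis and put $\ip xy=x^TAy$. A subspace of $\Q^n$ is \emph{regular} if $f$ is non-degenerate on it. For $f(v)\ne0$, the reflection in $v$ is
\[\sigma_vx=x-2\ip xv v/f(v).\]

A quantity is \emph{tame} if it is at most $\exp((\log L)^C)$. A rational vector, linear form or matrix is tame if its numerators and denominators are, and a subspace is tame if it has a tame basis. In each statement, the constants $C$ in the conclusion depend only on $f$ and on those in the hypotheses. We say that a parameter can be taken \emph{generic} if it can be made to avoid the zeros of any prescribed non-zero polynomial of bounded degree.

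A function $F$ on $\Q^n$ with $|F|\le1$ is \emph{biased} if there are a tame integer $D$, a box $\cB\subset[-DX,DX]^n$, $t\in\Q$ and $\theta\in\R^n$ such that
\begin{equation}\label{bias}
\Big|\sum_{\substack{x\in\cB\cap D^{-1}\Z^n\\ f(x)=t}}F(x)e(\theta\cdot x)\Big|\ge\frac{X^{n-2}}D .
\end{equation}
It is \emph{freely biased} if this holds without the condition $f(x)=t$ and with $X^n$ in place of $X^{n-2}$. The Fourier transform of an arithmetic progression has logarithmic $L^1$-norm. Hence these notions do not change if we allow further factors of tame size and period, or $O(1)$ conditions that a tame linear form lie in an interval or a progression. We use this without comment. After rescaling, we may assume that the sum in \eqref{bias} is over $\cB\cap\Z^n$.

A \emph{weight} is a function $h$ on $\Q$ with $|h|\le1$, supported on $D^{-1}\Z\cap[-DX,DX]$ for a tame $D$. We write $\|h\|_U$ for its Gowers norm of order $12$. This is defined by summing over all $12$-dimensional parallelepipeds in $\Q$ and dividing by $X^{13}$, so it is invariant under affine substitutions. We call $h$ \emph{structured} if $\|h\|_U^{-1}$ is tame. A \emph{product led by $(h,b)$} is a function
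\[F(x)=h(b(x))\,h_2(b_2(x))\cdots h_k(b_k(x)),\]
where $h,h_i$ are weights, $b\ne0$ and the $b_i$ are tame linear forms, and no $b_i$ is a multiple of $b$.

\begin{lemma}\label{vN}
If a product led by $(h,b)$ with at most $12$ factors is freely biased, then $h$ is structured.
\end{lemma}
\begin{proof}
Clear denominators and embed the sum in $(\Z/N\Z)^n$, where $N$ is prime and $N/X$ is large and tame. Expand the box and the phase in characters. A character is a function of one more linear form, and we absorb it into $h$ if that form is a multiple of $b$. Now apply Cauchy's inequality once for each of the at most twelve other forms, in a direction on which it vanishes and $b$ does not. This bounds the average by the $U^{12}(\Z/N\Z)$-norm of $h$.
\end{proof}

\section{Local densities and the main term}

For a compact open set $\Omega\subset\Z_p^n$ and a box $\cB\subset[-X,X]^n$, put
\begin{align*}
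\mu_p(\Omega)&=\lim_{k\to\infty}p^k\operatorname{meas}\{x\in\Omega:\ p^k\mid f(x)-t\},\\
\mu_\infty(\cB)&=\int_\R\int_\cB e\big(\beta(f(x)-t)\big)\,dx\,d\beta .
\end{align*}
With $\chi_p=(1-1/p)^{-n}\mu_p((\Z_p^\times)^n)$, the quantities in \eqref{HL} are
\begin{equation}\label{SI}
\mathfrak S(f,t)=\prod_p\chi_p,\qquad \mathfrak I_{f,t}(X)=\mu_\infty([1,X]^n).
\end{equation}
By Weyl differencing, the normalised Gauss sums of $f$ modulo $q$, with arbitrary linear terms, are $O(q^{-5/2})$, and the inner integral above is $O(X^n(1+X^2|\beta|)^{-2})$. Thus, uniformly in $t$,
\begin{equation}\label{dens}
\mu_p(\Z_p^n),\ \chi_p=1+O(p^{-3/2}),\qquad \mu_\infty(\cB)\ll X^{n-2}(X^{-n}\operatorname{vol}\cB)^{1/2}.
\end{equation}
Each non-singular solution modulo $p$ has $\mu_p$-measure $p^{1-n}$, and the singular ones have total measure $O(p^{-3/2})$.

\begin{lemma}\label{equi}
Uniformly in $t$, $\cB$, $a$ and $q\le X^c$, the number of $x\in\cB\cap\Z^n$ with $f(x)=t$ and $x\equiv a\pmod q$ is
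\[\mu_\infty(\cB)\prod_p\mu_p(a+q\Z_p^n)+O(X^{n-2-c}).\]
\end{lemma}
\begin{proof}
This is the classical circle method \cite{Birch}. Detect the congruence by additive characters, which do not affect Weyl differencing. For $T\le X$, the generating function is $O(X^nL^3T^{-5/2})$ outside the arcs $|r\alpha-s|\le TX^{-2}$, $r\le T$, and these have measure $O(T^2X^{-2})$. By dyadic summation it suffices to take $T$ to be a small power of $X$. On these arcs the sum is replaced, as usual, by a Gauss sum times an integral.
\end{proof}

We shall use this in probabilistic form. Let $D$ be tame and divisible by all small primes, and let
\[\cX(D)=\{x\in D^{-1}\Z^n\cap[-DX,DX]^n:\ f(x)=t\}.\]
Let $\E$ denote expectation for the product of the normalised measures $\mu_p$, $p\nmid D$. If $\varphi$ is a sum of a tame number of functions, each of tame size and of tame period prime to $D$, then
\begin{equation}\label{transfer}
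\sum_{x\in\cX(D)}\varphi(x)=|\cX(D)|\,\E\varphi+O(X^{n-2-c}),\qquad |\cX(D)|\le D^{O(1)}X^{n-2}.
\end{equation}

For $Q\ge2$ define, on $[1,X]$,
\[\Lambda_Q(x)=\big(1-\widetilde\chi(x)x^{\widetilde\beta-1}\big)\prod_{p\le Q}\frac p{p-1}1_{p\nmid x}.\]
Here $\widetilde\chi$ is the real primitive character of conductor at most $Q$ whose $L$-function has a real zero $\widetilde\beta\ge1-(1000\log Q)^{-1}$, and $\widetilde\chi=0$ if there is none. Our input on primes is due to Leng \cite{Leng} and rests on \cite{LSS}. We quote it from Matthiesen, Ter\"av\"ainen and Wang \cite[Proposition 4.6]{MTW}.

\begin{lemma}\label{leng}
If $\exp((\log L)^{1/c})\le Q\le\exp(L^{1/10})$, then $\|\Lambda1_{[1,X]}-\Lambda_Q\|_U\ll\exp(-(\log Q)^c)$.
\end{lemma}

From now on $\Lambda$ is restricted to $[1,X]$. Let $\Lambda^\sharp=\Lambda_{Q_0}$ with $Q_0=\exp(L^{1/10})$, and let $\widetilde q$ be the corresponding conductor (or $1$). Then $(\Lambda-\Lambda^\sharp)/L$ is a weight which is not structured.

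\begin{lemma}\label{model}
Let $\cC$ be a residue class to a tame modulus $M$ with $(M,\widetilde q)\ll1$, and let $\cB\subset[1,X]^n$ be a box. Let $g$ be a rational isometry of $f$ lying in $GL_n(\Z_p)$ for all $p\nmid M$, such that the coordinates of $gx$ are integers prime to $M$ for $x\in\cC$. Suppose that either $g=1$, or $\|g\|\ll1$ and $g\cB\subset[\delta X,X]^n$ with $\delta\gg1$. Put $\mu(\cC)=(M/\phi(M))^n\prod_{p\mid M}\mu_p(\cC)$. Then
\[\sum_{\substack{x\in\cB\cap\cC\\ f(x)=t}}\prod_{i=1}^n\Lambda^\sharp((gx)_i)=\mu(\cC)\Big(\mu_\infty(\cB)\prod_{p\nmid M}\chi_p+O(X^{n-2}L^{-K})\Big)+O(X^{n-2-c}).\]
\end{lemma}
\begin{proof}
Expand the product according to the set $I$ of indices at which $\widetilde\chi$ is chosen, and remove the factors $(gx)_i^{\widetilde\beta-1}$ by partial summation. Split into classes modulo $M$, $\widetilde q$ and the small primes, and sift by the other primes up to $Q_0$. The sieve has bounded dimension and, by Lemma \ref{equi}, level $X^c$. So the fundamental lemma \cite[Chapter 6]{FI} evaluates each sum as a product of local integrals, with an acceptable error. For $p\nmid M$ the map $g$ preserves $\mu_p$. By \eqref{dens}, the set $I=\emptyset$ therefore gives the main term.

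Let $i\in I$, and let $p\mid\widetilde q$ be large with $p\nmid M$. Modulo $p$, the section $x_i=0$ of the quadric has rank at least $3$, so it is reduced and absolutely irreducible, and no other coordinate vanishes on it. Hence the cover $y^2=\prod_{r\in I}x_r$ of the quadric is absolutely irreducible, and the local factor is $O(p^{-1/2})$ by the Lang--Weil estimate. The term is thus $\ll\mu(\cC)X^{n-2}\widetilde q^{\,-1/3}$, and $\widetilde q\gg L^{3K}$ by Siegel's theorem.
\end{proof}

\section{Rotations}

A tame subspace $E$ of dimension $3$ is \emph{movable} if $f|_E\ne0$ and $E\cap\ker A=0$. Identify $E\cap\Z^n$ with $\Z^3$, and let $\lambda(x)=\ip x{\cdot}|_E$. If $E$ is regular, let $x_E$ be the orthogonal projection of $x$ on $E$. Otherwise fix a tame primitive $r_0\in E\cap E^\perp$. Take $D$ so that the ranks of $f$, $f|_E$ and $\lambda$ are preserved modulo every $p\nmid D$. For such $p$, call $x\in\Z_p^n$ \emph{good} if
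\[p\nmid f(x_E)\big(t-f(x_E)\big)\quad(E\text{ regular}),\qquad p\nmid\ip x{r_0}\quad(\text{otherwise}).\]
This depends only on $\lambda(x)$ modulo $p$, and the quantities involved are invariant under all $\sigma_v$, $v\in E$. We record two facts.
\begin{itemize}
\item[(G1)] On the good values, the distribution of $\lambda(x)$ in $\Z_p^3$ has density $1+O(1/p)$.
\item[(G2)] If $v\in E$ is non-zero and isotropic modulo $p$, and not proportional to $r_0$ modulo $p$, then all but a proportion $O(1/p)$ of the $\lambda$ with $\lambda(v)\equiv0$ are good.
\end{itemize}
For regular $E$, the density in (G1) is, up to normalisation, that of the representations of a unit by $f|_{E^\perp}$, which has rank at least $2$. Otherwise, translation along $r_0$ fixes $\lambda$ and changes $f$ linearly with unit slope. In (G2), the bad $\lambda$ are the zeros of a polynomial of bounded degree which is non-zero on the plane $\lambda(v)\equiv0$.

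\begin{lemma}\label{rot}
Let $E$ be movable, let $|F|,|G|\le1$, and suppose that $G$ is invariant under all $\sigma_v$, $v\in E$. If $FG$ is biased, then so is $F\cdot\overline{F\circ g}$, where $g=\sigma_w\sigma_v$ for some tame generic $(v,w)\in E^2$. The same holds for free bias.
\end{lemma}
\begin{proof}
Choose a tame primitive $v_0\in E$ with $d=f(v_0)\ne0$. Enlarge $D$ so that $d\mid D$ and $D$ exceeds a large power of all the data. Let $H$ be a large power of $D$. Let $\cV$ be the set of $v\equiv v_0\pmod{dD}$ with $|v-Hv_0|\le H/D$ for which $N_v=f(v)/d\asymp H^2$ has no prime factor below $H^c$. The sieve gives $|\cV|\ge D^{-O(1)}H^3\log^{-2}H$. We discard the at most $D^{O(1)}H^{3-c}$ vectors that are zero, or proportional to $r_0$, modulo some prime $p\ge H^c$. Put $\xi_v(x)=N_v$ if $N_v\mid\ip xv$ and $x$ is good at each $p\mid N_v$, and $\xi_v(x)=0$ otherwise. By (G1) and (G2),
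\[\E\xi_v=1+O(H^{-c}),\qquad \E\xi_v\xi_w\le\big(1+O(H^{-c})\big)m(v,w),\]
where $m(v,w)=\gcd(N_v,N_w,v\wedge w)$.

Fix $v$ and one of the $O(1)$ divisors $m>1$ of $N_v$. If $m\mid v\wedge w$, then $(v\wedge w)/m$ lies in an integral plane lattice of covolume $|v|$, and it determines $w$ up to $O(1)$ choices. So there are at most $D^{O(1)}(H^3/m^2+H^2/m+1)$ such $w$. As $H^c\le m\ll H^2$, the mean of $m(v,w)-1$ over $\cV^2$ is $O(H^{-c/2})$. Hence $\Xi=|\cV|^{-1}\sum_v\xi_v$ satisfies $\E(\Xi-1)^2\ll H^{-c/2}$.

By \eqref{transfer} we may now insert $\Xi$ into the sum \eqref{bias} for $FG$. Write
\begin{equation}\label{Psi}
\Psi(y)=F(y)e(\theta\cdot y)1_{\cB\cap\Z^n}(y).
\end{equation}
If $\xi_v(y)\Psi(y)\ne0$ and $f(y)=t$, then $x=\sigma_vy$ lies in $\cX=\cX(D^{O(1)})$, and $\xi_v(x)=\xi_v(y)$. Since $G(x)=G(y)$, we obtain
\[\frac{X^{n-2}}{2D}\le\sum_{x\in\cX}\Big|\frac1{|\cV|}\sum_{v\in\cV}\xi_v(x)\Psi(\sigma_vx)\Big| .\]
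By Cauchy's inequality, the mean over $\cV^2$ of
\[\sum_{x\in\cX}\xi_v(x)\xi_w(x)\Psi(\sigma_vx)\overline{\Psi(\sigma_wx)}\]
is at least $D^{-O(1)}X^{n-2}$. The non-generic pairs form a proportion $O(H^{-1/2})$, so they contribute at most $D^{O(1)}H^{-c/2}X^{n-2}$. Choose a generic pair for which the sum is large, and return to the variable $y=\sigma_vx$. For free bias use Haar measure in place of $\mu_p$, with $t=0$ in the definition of goodness.
\end{proof}

Interchanging $v$ and $w$ inverts $g$, and $v=w$ gives $g=1$. So a Zariski open condition holds for generic $g$ if it holds for $g=1$, and generic conditions may also be imposed on $g^{-1}$. Let $b$ be a linear form with $b|_E\ne0$, and let $E_b=E\cap\ker b$. Scale $v$ and $w$ so that $b(v)=b(w)=1$, and put $u=w-v\in E_b$. A direct calculation gives
\begin{equation}\label{move}
b(gx)-b(x)=-\frac2{f(w)}\Big(\ip xu+\frac{f(u)}{f(v)}\ip xv\Big).
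\end{equation}
To first order in $u$ this is $-2\ip xu/f(v)$. As $u$ ranges over a plane, $b\circ g$ is generically not a multiple of $b$. We can now read off the following.

\begin{lemma}\label{generic}
Let $E$ be movable and $b|_E\ne0$. Then the following hold for generic $g$.
\begin{itemize}
\item[(i)] If $F$ is a product led by $(h,b)$, then so is $F\cdot\overline{F\circ g}$.
\item[(ii)] Let $W\subset\ker b$ be a subspace with $W\not\perp E$. Then $b\circ g$ is non-zero on $W$, unless both $W\perp E_b$ and $f|_{E_b}=0$.
\end{itemize}
\end{lemma}

The next lemma removes the quadratic equation once two variables carry no weight.

\begin{lemma}\label{term}
Let $F$ be a product led by $(h,b)$ with at most $6$ factors, all of whose forms vanish on a tame regular plane $U$. Let $|G|\le1$, and let $G$ depend only on the orthogonal projection on $U$. If $FG$ is biased, then $h$ is structured.
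\end{lemma}
\begin{proof}
Let $Z$ denote various tame quantities. Pass to orthogonal bases of $U$ and $U^\perp$, and clear denominators. The hypothesis becomes $|\sum_m\alpha(t-m)\beta(m)|\ge X^{n-2}/Z$. Here $|\alpha(m)|$ is at most the number of representations of $m$ by $f|_U$ in a box, and $\beta(m)$ is the sum of $F(y)e(\theta\cdot y)$ over the points $y$ of a box in $U^\perp$ with $f(y)=m$.

In such boxes a regular binary form represents $m\ne0$ at most $Z\tau(|m|)$ times, and $0$ at most $ZX$ times. Since $f|_{U^\perp}$ has rank at least $3$, it follows that
\[\sum_{m\ne0}|\alpha(m)|^4\le ZX^2,\qquad\sum_m|\beta(m)|^2\le ZX^{2n-6},\qquad|\alpha(0)\beta(t)|\le X^{n-3+o(1)}.\]
So the terms with $m\ne t$ and $|\alpha(t-m)|>T$ contribute at most $ZX^{n-2}/T$. Taking $T$ large and tame, we get $\sum_m|\beta(m)|\ge X^{n-2}/Z$. Therefore $FG'$ is freely biased, where $G'(u+y)=\overline{\operatorname{sgn}\beta(f(y))}$ for $u\in U$, $y\in U^\perp$. Choose a tame regular $E\subset U^\perp$ of dimension $3$ with $b|_E\ne0$, and apply Lemmas \ref{rot}, \ref{generic}(i) and \ref{vN}.
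\end{proof}

\section{Reflections}

In this section we show that one of the two reflections in Lemma \ref{rot} can be prescribed.

\begin{proposition}\label{refl}
Let $E,F,G$ be as in Lemma \ref{rot}, with $E$ regular, and let $z\in E$ be tame with $f(z)\ne0$. If $FG$ is biased, then so is $F\cdot\overline{F\circ(\sigma_z\sigma_v)}$ for some tame generic $v\in E$.
\end{proposition}

Let $\Phi$ be the polynomial whose zeros are to be avoided. Since $v$ can be rescaled, we may take $\Phi$ homogeneous.

\subsection{Quaternions}
Identify $E$ with the pure part of a quaternion algebra with tame integral structure constants, so that $f|_E$ is a tame multiple of the reduced norm $\Nr$. Let $\cO\cong\Z^4$ be the order spanned by the standard basis, and scale $z$ into $\cO$. For invertible $\gamma$, let $g_\gamma$ act as $x\mapsto\gamma x\gamma^{-1}$ on $E$ and trivially on $E^\perp$. If $\tr(z\vartheta)=0$, then $v=z\vartheta$ is pure and
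\begin{equation}\label{pure}
g_\vartheta=g_z^{-1}g_v=\sigma_z\sigma_v .
\end{equation}

Take $j=\lceil(\log L)^C\rceil$, so that $e^j$ exceeds $L$ and all the data so far. With a large integer constant $\kappa$ to be chosen last, put
\begin{gather*}
\Delta=j^j,\qquad \ell=j^\kappa,\qquad P_i=2^i\exp(j^2)\quad(1\le i\le j),\\
P_0=\exp(\ell j^4),\qquad R=P_1\cdots P_j,\qquad Y=(P_0R)^{1/2}.
\end{gather*}
All of these are tame. We write $a\lesssim b$ for $a\le\Delta^{O(1)}b$, \emph{with an exponent independent of $\kappa$}, and $a\approx b$ for $a\lesssim b\lesssim a$. Note that $\ell$, $\log P_0$ and $\prod_{i\ge1}\log P_i$ are $\lesssim1$, whereas $\ell^j=\Delta^\kappa$. Also $\Delta=P_1^{o(1)}$ and $R=Y^{o(1)}$.

For a prime $p>P_1$ identify $\cO\otimes\Z_p$ with $M_2(\Z_p)$. A \emph{label} is a pair $a=(p,\mathfrak l)$, where $\mathfrak l$ is a line in $\F_p^2$. Let $\Omega_i$ be the set of labels with $P_i<p\le2P_i$, so that $|\Omega_i|\asymp P_i^2/\log P_i$. Put $\xi_a(x)=p$ if $x$ is good at $p$ and $\mathfrak l$ is an eigenline of $x_E$ modulo $p$, and $\xi_a(x)=0$ otherwise. At most two labels over $p$ have $\xi_a(x)\ne0$. The eigenline condition says that $x_E$ is orthogonal to the nilpotent matrices with kernel $\mathfrak l$. Hence $\E\xi_a=1+O(1/p)$ by (G1) and (G2).

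For a set $\nu$ of labels with distinct primes, let $m_\nu$ be the product of these primes and $\xi_\nu=\prod_{a\in\nu}\xi_a$. Let $J_\nu$ be the left ideal, of index $m_\nu^2$, of all $\gamma\in\cO$ that annihilate $\mathfrak l$ modulo $p$ for each $(p,\mathfrak l)\in\nu$. For $\gamma,\gamma'\in J_\nu$ we have $\gamma'\bar\gamma\in m_\nu\cO$.

Let $\cN$ consist of the sets $\nu$ with one label from $\Omega_0$ and $\ell$ labels from each of $\Omega_1,\ldots,\Omega_j$. Let $\cI$ consist of the sets $I$ with $\ell-1$ labels from each of $\Omega_1,\ldots,\Omega_j$. Every $\nu\in\cN$ contains $\ell^j$ members of $\cI$, and every $I\in\cI$ lies in $(1+o(1))\prod_i|\Omega_i|\approx Y^4$ members of $\cN$. Thus
\begin{equation}\label{count}
\ell^j|\cN|\approx|\cI|Y^4 .
\end{equation}
For $\nu,\nu'\in\cN$ we have
\begin{equation}\label{moments}
\begin{gathered}
\E\xi_\nu=1+O(P_1^{-1/2}),\qquad\E\xi_\nu\xi_{\nu'}\le\big(1+O(P_1^{-1/2})\big)m_{\nu\cap\nu'},\\
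\frac1{|\cN|}\sum_{\nu'\in\cN}m_{\nu\cap\nu'}\le\prod_{p\mid m_\nu}\Big(1+O\Big(\frac{\ell\log p}p\Big)\Big)=1+O(P_1^{-1/2}).
\end{gathered}
\end{equation}

\begin{lemma}\label{gammas}
There are sets $\cN_0\subset\cN$ and $\cI_0\subset\cI$, and an integer $0<|d|\lesssim1$, with the following properties. Each $\nu\in\cN_0$ has an element $\gamma_\nu\in J_\nu$ with $\Nr\gamma_\nu=dm_\nu$ and $|\gamma_\nu|\approx m_\nu^{1/2}$. Moreover $|\cI_0|\approx|\cI|$, each $I\in\cI_0$ lies in $\approx Y^4$ members of $\cN_0$, and $J_I$ has a reduced basis with lengths $\approx m_I^{1/2}$.
\end{lemma}
\begin{proof}
Consider the at least $m$ sets $\nu$ in $\cN$, or in $\cI$, with a given $m_\nu=m$. Suppose that a shortest vector $\gamma$ of $J_\nu$ has length at most $\Delta^{-C}m^{1/2}$. Since $m\mid\Nr\gamma$, we have $\Nr\gamma=0$. Also $\gamma=r\gamma_0$ with $r\mid m$ and $\gamma_0$ primitive, and $\gamma_0$ determines the labels at the primes not dividing $r$. By H\"older's inequality and the fourth moment of quadratic Weyl sums, the diagonal form $\Nr$ has $O(T^2\log2T)$ zeros of length at most $T$, for $T\ge1$. So the number of such $\nu$ is
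\[\ll\Delta^{-2C}m\log m\sum_{r\mid m}r^{-2}\prod_{p\mid r}(p+1)=o(m).\]
For the other $\nu$, Minkowski's theorem gives a reduced basis with lengths $\approx m^{1/2}$. Some basis vector, or sum of two basis vectors, has non-zero norm. It remains to apply the pigeonhole principle to the value of $d$ over the pairs $I\subset\nu$.
\end{proof}

The $\gamma_\nu$ are pairwise non-proportional, and their contents divide $d$. Write $g_\nu=g_{\gamma_\nu}$. Modulo each $p\mid m_\nu$ the matrix $\gamma_\nu$ has rank one, and its images form a set of labels $\nu^*\in\cN$. The map $\nu\mapsto\nu^*$ has fibres of size $\lesssim1$, because $\nu^*=\nu'^*$ implies that $\bar\gamma_\nu\gamma_{\nu'}/m_\nu$ is an element of $\cO$ of size $\lesssim1$. Conjugation by $\operatorname{diag}(p,1)$ shows that $g_\nu$ maps the support of $\xi_\nu$ onto that of $\xi_{\nu^*}$, among the points integral at the primes dividing $m_\nu$.

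\subsection{A positive semidefinite matrix}
Fix $I\in\cI_0$, and identify $J_I$ with $\Z^4$ by its reduced basis. In these coordinates the $\gamma_\nu$ with $\nu\supset I$ have length $\approx Y$, and
\[\omega(\gamma,\gamma')=\tr(z\gamma'\bar\gamma)/m_I\]
is a non-degenerate integral alternating form with coefficients $\lesssim1$. The lattice $\cL_\nu=\{\gamma\in J_I:\omega(\gamma_\nu,\gamma)=0\}$ has covolume $\approx Y$. Let $\Gamma$ be the set of $\nu\in\cN_0$, $\nu\supset I$, for which $\cL_\nu$ has no non-zero vector shorter than $Y^{1/8}$. This omits $\lesssim Y^{7/2}$ sets. For $\nu\in\Gamma$, a reduced basis of $\cL_\nu$ has lengths $\lesssim Y^{3/4}$. With respect to that basis,
\begin{equation}\label{box}
\text{the }\gamma_{\nu'}\in\cL_\nu\text{ lie in a box with}\lesssim Y^2\text{ points and all sides at least }Y^{1/5}.
\end{equation}

Call distinct $\nu,\nu'\in\Gamma$ \emph{orthogonal} if $\gamma_{\nu'}\in\cL_\nu$, that is, if $\vartheta=\gamma_{\nu'}\gamma_\nu^{-1}$ satisfies $\tr(z\vartheta)=0$. Call them an \emph{edge} if, in addition, the following hold for both $\vartheta$ and $\bar\vartheta$:
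\begin{itemize}
\item[(a)] no prime occurs in both $\nu\setminus I$ and $\nu'\setminus I$;
\item[(b)] $\tr(z\rho\vartheta)\ne0$ for every non-scalar $\rho\in\cO$ with $|\rho|\le Y^{1/100}$;
\item[(c)] $\Phi(z\vartheta)\ne0$.
\end{itemize}
This relation is symmetric, and an edge determines $I=\nu\cap\nu'$. A \emph{cell} is a subset of $\Gamma$ obtained by fixing the $j$ labels of $\nu\setminus I$ in $\Omega_1,\ldots,\Omega_j$.

\begin{lemma}\label{edges}
Let $\nu\in\Gamma$.
\begin{itemize}
\item[(i)] The number of $\nu'$ orthogonal to $\nu$ but not forming an edge with it is $\lesssim Y^2/P_1$.
\item[(ii)] The number of edges from $\nu$ to a given cell is $\lesssim Y^2/R^2$.
\item[(iii)] Taking all $I$ together, at most one edge joins $\nu$ to a set $\nu'$ with a given label in $\Omega_0$.
\end{itemize}
\end{lemma}
\begin{proof}
Since $z$ is invertible, the failure of (b) or (c), or of (a) at the largest prime, places $\gamma_{\nu'}$ on one of $O(Y^{1/25})$ proper subvarieties of $\cL_\nu\otimes\Q$ of bounded degree. In the last case these are the $Y^{o(1)}$ possible level sets of $\Nr$. For each of the other $j$ primes $p$ of $\nu\setminus I$, the form $\Nr$ does not vanish identically on the hyperplane $\cL_\nu$ modulo $p$. So (i) follows from \eqref{box}.

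Let $a=(p,\mathfrak l)$ with $p\nmid m_\nu$. Then $\bar\gamma_\nu z$ is invertible modulo $p$, so $\gamma\mapsto\tr(\bar\gamma_\nu z\gamma)$ is non-zero on $J_{\{a\}}$ modulo $p$. Hence $\cL_\nu\cap J_{\{a\}}$ has index $p^2$ in $\cL_\nu$, and (ii) follows from \eqref{box}.

Finally, suppose that $\nu'\ne\nu''$ violate (iii). Then $\rho=\gamma_{\nu''}\bar\gamma_{\nu'}/m_{\nu'\cap\nu''}$ is a non-scalar element of $\cO$ with $|\rho|\lesssim R^2$. As $\rho\vartheta$ is proportional to $\gamma_{\nu''}\gamma_\nu^{-1}$, we have $\tr(z\rho\vartheta)=0$, contrary to (b).
\end{proof}

Below, $\|\cdot\|$ is the operator norm, $\one$ is the vector of ones, and $\succeq$ is the positive semidefinite order. Let $\varepsilon=\Delta^{-C_0}$. In Lemma \ref{psd} and in the proof of Lemma \ref{norm}, the exponents in $\lesssim$ may depend on $C_0$.

\begin{lemma}\label{psd}
There are $\Gamma_I\subset\Gamma$ with $|\Gamma_I|\ge|\Gamma|/2$ and real symmetric matrices $S_I,B_I$ indexed by $\Gamma_I$ with the following properties. The matrix $S_I$ is supported on edges and has entries $\lesssim Y^{-2}$, the entries of $S_I-B_I$ are $\lesssim Y^{-4}$ in modulus, and
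\[\|B_I\|\le\varepsilon,\qquad S_I-B_I\succeq Y^{-4}\one\one^T .\]
\end{lemma}
\begin{proof}
Let $T$ be a large power of $\Delta$. In this paragraph the exponents in $\lesssim$ do not depend on $T$. The number $n_\nu$ of $\beta\in\cL_\nu$ with $0<|\beta|\le Y/T$ is $\approx Y^2T^{-3}$. For $\alpha,\beta\in\Z^4$ with $\omega(\alpha,\beta)=0$ and $0<|\beta|\le Y/T$, define a vector indexed by $\Gamma$ by
\[\varphi_{\alpha,\beta}(\nu)=n_\nu^{-1}\,1_{\gamma_\nu\in\{\alpha+\beta,\ldots,\alpha+T\beta\}}.\]
These vectors sum to $T\one$. The number of non-zero ones is at most some $V\approx Y^6T^{-3}$, since each $\beta$ admits $\lesssim Y^3\gcd(\beta)/|\beta|$ values of $\alpha$. By Cauchy's inequality,
\[S^0:=VT^{-2}Y^{-4}\sum_{\alpha,\beta}\varphi_{\alpha,\beta}\varphi_{\alpha,\beta}^T\succeq Y^{-4}\one\one^T .\]
The diagonal entries of $S^0$ are $\lesssim1/T$. Two points lie in at most $T^2$ progressions, so the other entries are $\lesssim T^3Y^{-2}$, and they are supported on orthogonal pairs. Let $S$ be the restriction of $S^0$ to edges. By Lemma \ref{edges}(i) we have $\|S-S^0\|\lesssim1/T+T^3/P_1$, and we fix $T$ so that $\|S-S^0\|\le\varepsilon$.

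Write $S-Y^{-4}\one\one^T=S^++B$, where $S^+$ is the part belonging to the eigenvalues greater than $\varepsilon$. Then $\|B\|\le\varepsilon$. We claim that there are $\lesssim Y^8$ closed walks of length four along edges. By \eqref{box} this holds for the walks with a repeated vertex. In any other walk, opposite vertices span two planes that are $\omega$-orthogonal. If one has covolume $s$, the other has covolume $\approx s$, and each contains $\lesssim Y^2/s$ points of length $\lesssim Y$. There are $O(s^4)$ rational planes of covolume at most $s$, by Schmidt \cite{Schmidt}, and the claim follows on summing dyadically.

Thus $\tr S^4\lesssim1$, and so $\tr S^+\le\varepsilon^{-3}\tr(S-Y^{-4}\one\one^T)^4\lesssim1$. Let $\Gamma_I$ be the set where the diagonal of $S^+$ is at most twice its mean. Since $S^+\succeq0$, all its entries on $\Gamma_I$ are $\lesssim Y^{-4}$. Restricting $S$ and $B$ to $\Gamma_I$ proves the lemma.
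\end{proof}

A cell has at most $P_0^2$ elements. So Lemmas \ref{edges}(ii) and \ref{psd} give
\begin{equation}\label{cell}
\sum_{\nu'\text{ in a cell}}|B_I(\nu,\nu')|\lesssim R^{-2}.
\end{equation}

\subsection{A random matrix}
Define a real symmetric matrix $M=M(x)$, indexed by $\cN$, by
\[M(\nu,\nu')=\xi_{\nu\setminus I}^{1/2}\,B_I(\nu,\nu')\,\xi_{\nu'\setminus I}^{1/2}\]
if $\nu,\nu'\in\Gamma_I$ satisfy (a) for some $I\in\cI_0$, and $M(\nu,\nu')=0$ otherwise. Let $q$ be an even integer with $\log|\cN|\le q\ll\log P_0$, and write $\|M\|_q=(\E\|M\|^q)^{1/q}$. In this norm, a maximum over at most $|\cN|$ random variables costs only a bounded factor.

\begin{lemma}\label{norm}
If $\kappa$ is large in terms of $C_0$, then $\|M\|_q\le\Delta\varepsilon\ell^j$.
\end{lemma}
\begin{proof}
Colour the primes red or blue at random. Let $\zeta_a=\xi_a$ on red primes and $\zeta'_a=\xi_a$ on blue primes, both being zero otherwise. Then $M$ is $4^{j+1}$ times the average over colourings of the matrix with entries $\sum_I(\zeta_{\nu\setminus I}\zeta'_{\nu'\setminus I})^{1/2}B_I(\nu,\nu')$. Fix a colouring, and call this matrix $M'$. The $2j+2$ families $(\zeta_a)_{a\in\Omega_i}$ and $(\zeta'_a)_{a\in\Omega_i}$ are independent.

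Let $W$ be a fixed matrix of order at most $|\cN|$ whose columns carry labels from $\Omega_i$, and let $W_a$ consist of the columns with label $a$. Multiply these columns by $\zeta_a^{1/2}$. The resulting matrix $W\zeta^{1/2}$ satisfies
\begin{equation}\label{chernoff}
\|W\zeta^{1/2}\|_q\ll\|W\|+(qP_i)^{1/2}\max_a\|W_a\|.
\end{equation}
Indeed, $W\zeta W^T$ is a sum over primes of independent positive semidefinite matrices of norm at most $\varrho=4P_i\max_a\|W_a\|^2$, and its mean has norm at most $2\|W\|^2$. By the matrix Chernoff inequality \cite[Theorem 1.1]{Tropp}, its norm exceeds $s\ge12\|W\|^2$ with probability at most $|\cN|2^{-s/\varrho}$. This gives \eqref{chernoff}. The same holds for rows, and for $\zeta'$.

Let $M_I$ be $B_I$ with the random factors from $\Omega_1,\ldots,\Omega_j$ inserted, but not those from $\Omega_0$. Consider a submatrix of $B_I$ obtained by fixing some of these $j$ labels in the rows and some in the columns, and let $P$ be the product of all the corresponding $P_i$. By \eqref{cell}, the bound $|\Omega_i|\le P_i^2$ and Schur's test, its norm is $\lesssim1/P$. So $2j$ applications of \eqref{chernoff} give
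\[\|M_I\|_q\le C^j\big(\varepsilon+\Delta^{O(1)}(q/P_1)^{1/2}\big)\le2C^j\varepsilon .\]
Each $\nu$ lies in at most $\ell^j$ of the sets $\Gamma_I$. Hence $W=\sum_IM_I$ satisfies $\|W\|_q\ll C^j\varepsilon\ell^j$.

It remains to insert the factors from $\Omega_0$. The random factors in $M_I$ are at most $2^jR$, and in each row they vanish outside at most $R$ cells. By \eqref{cell}, the absolute row and column sums of $W$ are therefore $\lesssim\ell^j$. If such a sum is restricted to a given label in $\Omega_0$, then by Lemmas \ref{edges}(iii) and \ref{psd} it is
\[\lesssim RY^{-2}+\ell^jR^2Y^{-4}\lesssim1/P_0 .\]
The point is that no factor $\ell^j$ remains here. By Schur's test, fixing the label in $\Omega_0$ on one side leaves a matrix of norm $\lesssim(\ell^j/P_0)^{1/2}$, and fixing it on both sides leaves one of norm $\lesssim1/P_0$. Two more applications of \eqref{chernoff} yield
\[\|M'\|_q\ll C^j\varepsilon\ell^j+\Delta^{O(1)}\ell^{j/2}.\]
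Since $\ell^j=\Delta^\kappa$ and $(4C)^j=o(\Delta)$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{refl}}
The exponents in $\lesssim$ are now independent of $C_0$ as well, unless we say otherwise. Let $\Xi$ be the mean of $\xi_{\nu^*}$ over the pairs $I\in\cI_0$, $\nu\in\Gamma_I$. Each value of $\nu^*$ occurs with frequency $\lesssim1/|\cN|$, so \eqref{moments} gives $\E(\Xi-1)^2\lesssim P_1^{-1/2}$. As in Lemma \ref{rot}, we insert $\Xi$ into \eqref{bias} and substitute $y=g_\nu x$. The points $x$ lie in $\cX=\cX(D')$, where $D'\lesssim1$ does not depend on $\nu$. With $\Psi$ as in \eqref{Psi}, put
\[u_\nu(x)=\Psi(g_\nu x),\qquad \mathcal T=X^{n-2}|\cI|Y^4 .\]
We obtain
\[\mathcal T\lesssim\sum_{x\in\cX}\sum_{I\in\cI_0}\xi_I\Big|\sum_{\nu\in\Gamma_I}\xi_{\nu\setminus I}u_\nu\Big| .\]
Since $\sum_{x\in\cX}\xi_I\lesssim X^{n-2}$, Cauchy's inequality and Lemma \ref{psd} give
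\begin{equation}\label{lower}
\mathcal T\lesssim\Sigma(S)-\Sigma(B),\qquad
\Sigma(S)=\sum_{x\in\cX}\sum_{I\in\cI_0}\xi_I\sum_{\nu,\nu'\in\Gamma_I}S_I(\nu,\nu')\xi_{\nu\setminus I}\xi_{\nu'\setminus I}u_\nu\overline{u_{\nu'}},
\end{equation}
where $\Sigma(B)$ is defined in the same way.

Consider first the pairs in $\Sigma(B)$ for which (a) fails, including $\nu=\nu'$. They are not edges, so $|B_I(\nu,\nu')|\le\Delta^{O_{C_0}(1)}Y^{-4}$. As $\sum_{\mathfrak l}\xi_{(p,\mathfrak l)}\le2p$, the sum of $\xi_{\nu\setminus I}\xi_{\nu'\setminus I}$ over these pairs is $\lesssim Y^8/P_1$. They therefore contribute $O(\mathcal TP_1^{-1/2})$.

For each $x$, the other pairs give the quadratic form of $M(x)$ at the vector $(\xi_\nu^{1/2}u_\nu)$. Their total is at most $\sum_x\|M(x)\|\sum_\nu\xi_\nu(x)$. Now $\|M\|^q\le\tr M^q\le|\cN|\|M\|^q$, and $\tr M^q$ is a sum of $|\cN|^q$ functions of size and period at most $P_0^{O(q)}$. These numbers are tame, so \eqref{transfer} applies to $\tr M^q$. By \eqref{transfer} and \eqref{moments} we also have $\sum_x(\sum_\nu\xi_\nu)^2\lesssim X^{n-2}|\cN|^2$. H\"older's inequality, Lemma \ref{norm} and \eqref{count} now show that these pairs contribute
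\[\lesssim X^{n-2}|\cN|\,\varepsilon\ell^j\lesssim\varepsilon\mathcal T .\]

Choose first $C_0$ and then $\kappa$ sufficiently large. Then \eqref{lower} gives $\mathcal T\lesssim\Sigma(S)$. Hence there are an edge $\nu,\nu'$ and a tame $Z$ with
\[\Big|\sum_{x\in\cX}\xi_{\nu\cup\nu'}(x)\Psi(g_\nu x)\overline{\Psi(g_{\nu'}x)}\Big|\ge\frac{X^{n-2}}Z .\]
Thus $F\cdot\overline{F\circ g_\vartheta}$ is biased for $\vartheta=\gamma_{\nu'}\gamma_\nu^{-1}$. By \eqref{pure} and (c), this is the assertion. \qed

\section{Control by Gowers norms}

\begin{lemma}\label{blocks}
Let $E_0$ and $E_1$ be tame regular subspaces of dimension $3$. Let $F$ be a product led by $(h,b)$ with at most $3$ factors, all of whose forms vanish on $E_0$, and suppose that $b|_{E_1}\ne0$. Let $|G|\le1$, and let $G$ be invariant under translations by $E_1$. If $FG$ is biased, then $h$ is structured.
\end{lemma}
\begin{proof}
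Apply Lemma \ref{rot} to $E_1$. If $E_0\perp E_1$, then $g$ fixes $E_0$, and we conclude by Lemmas \ref{generic}(i) and \ref{term}. Otherwise replace $G$ by $\overline{F\circ g}$ and $E_1$ by $g^{-1}E_0$. A regular ternary space has no totally isotropic plane, so Lemma \ref{generic}(ii), applied to $g^{-1}$, shows that the hypotheses persist. Moreover the pairing between $E_0$ and the new $E_1$ is non-singular, because it is so for $g=1$.

Perform this replacement once more. As the pairing is non-singular, every line in $E_0$ has the shape $E_0\cap v^\perp\cap w^\perp$ with $v,w\in E_1$. For generic $(v,w)$ this line is thus spanned by a vector $z$ with $f(z)\ne0$. Since $gz=z$, we have $z\in E_0\cap E_1$ after the replacement.

Now apply Proposition \ref{refl} to $E_1$ and $z$. As $z\in E_0$, we have $F\circ\sigma_z=F$, so $F\cdot\overline{F\circ\sigma_v}$ is biased for a generic $v\in E_1$. All its forms vanish on $U=E_0\cap v^\perp$, which is generically a regular plane. The product is led by $(h,b)$, because generically $b(\sigma_vz)\ne0$, whereas the forms of $F$ vanish at $z$. Lemma \ref{term} completes the proof.
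\end{proof}

Coordinate subspaces need not be regular, but one rotation will produce regular ones. On the linear forms vanishing on $\ker A$, define the dual pairing by $[b,\ip{\cdot}u]=b(u)$. If some such forms have a non-singular Gram matrix, then their common kernel is regular modulo $\ker A$. We write $b'=b\circ g$.

\begin{proposition}\label{six}
Suppose that either $A$ is non-singular and $n\ge6$, or $n=6$, $\rank(A)=5$ and $A$ has no zero row. Let $h_1,\ldots,h_n$ be weights. If $\prod_ih_i(x_i)$ is biased, then $h_1$ is structured.
\end{proposition}
\begin{proof}
In the singular case let $k$ span $\ker A$. It has at least two non-zero coordinates. Suppose first that its support is $\{1,i\}$. Then $f$ depends on $x_1$ and $x_i$ only through $b=k_ix_1-k_1x_i$. Absorb the box and the phase into the weights, and put $\psi(m)=(ZX)^{-1}\sum_{b=m}h_1(x_1)h_i(x_i)$, with $Z$ large and tame. Then $|\psi|\circ b$ is biased, so $|\psi|$ is structured by Lemma \ref{term}, and $X/\sum|\psi|^2$ is tame. By Parseval's identity $h_1(x_1)$ is freely biased, and Lemma \ref{vN} applies.

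In the other cases we claim that $x_2,\ldots,x_n$ can be renumbered so that $E=\operatorname{span}(\be_1,\be_2,\be_3)$ is movable and, according to the case, the block of $A^{-1}=(a^{r,s})$ on $\{2,3\}$ is non-zero, or $k_3\ne0$. For non-singular $A$ this is clear if $a_{1,1}\ne0$, and otherwise it follows from $\sum_{r,s\ge2}a_{r,s}a^{r,s}=n-2$. For singular $A$ we may assume that $k_3k_6\ne0$. Then $f$ is non-zero on $\operatorname{span}(\be_1,\be_3,\be_r)$ for some $r\in\{2,4,5\}$. Otherwise rows $1$ and $3$ would vanish outside column $6$, and $k$ would be supported on $\{1,3\}$. This proves the claim.

By Lemma \ref{rot}, the product $\prod_{i\le3}h_i(x_i)\overline{h_i(x_i')}$ is biased for a generic $g$. Let $W=\operatorname{span}(\be_4,\ldots,\be_n)$. If $W\perp E$, then $W$ contains a regular plane, and Lemmas \ref{generic}(i) and \ref{term} apply. So let $W\not\perp E$. The exception in Lemma \ref{generic}(ii), for $b=x_1$, would force rows $2$ and $3$ to vanish outside column $1$, contrary to $E\cap\ker A=0$. Hence $x_1',x_1,x_2,x_3$ are independent, and by symmetry so are $x_1,x_1',x_2',x_3'$.

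We next show that $f$ has rank at least $3$ on the common kernel of $x_1',x_2,x_3$. We use \eqref{move} with $b=x_1$ and $u=u_2\be_2+u_3\be_3$. If $A$ is non-singular, the only entries of the Gram matrix that depend on $g$ are $[x_1',x_2]$ and $[x_1',x_3]$. To first order they change by fixed non-zero multiples of $u_2$ and $u_3$, so they are algebraically independent. The determinant is a polynomial in them with non-zero quadratic part, by our choice of $\{2,3\}$. So it is generically non-zero.

If $A$ is singular, use the forms $c_1=x_1'-k_1x_3/k_3$ and $c_2=x_2-k_2x_3/k_3$. Their common kernel is the direct sum of $\Q k$ and the space in question. To first order, $[c_1,c_2]$ and $[c_1,c_1]$ change by fixed non-zero multiples of $k_3u_2-k_2u_3$ and $k_1u_3$. So they are algebraically independent if $k_1\ne0$. If $k_1=0$, the second is constant and the first is not. In both cases the Gram determinant is generically non-zero.

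By symmetry, $f$ also has rank at least $3$ on the common kernel of $x_1,x_2',x_3'$. Choose regular $E_0$ and $E_1$ in these two kernels, with $x_1'$ non-zero on $E_1$, and apply Lemma \ref{blocks} to $F=\overline{h_1(x_1')}h_2(x_2)h_3(x_3)$.
\end{proof}

\begin{proposition}\label{five}
Let $n=5$, and let $F$ be a product led by $(h,b_1)$ with four forms $b_1,\ldots,b_4$. Suppose that their common kernel $U$ is a line, or is a plane with $f|_U\ne0$, or contains a regular plane. If $F$ is biased, then $h$ is structured.
\end{proposition}
\begin{proof}
The last case is Lemma \ref{term}. In the others we may assume that $b_1,b_3,b_4$ are independent. Put $E=\ker b_3\cap\ker b_4$ and $W=\ker b_1\cap\ker b_2$. Since $A$ is non-singular, counting dimensions shows that $E$ is movable and $W\not\perp E$. Apply Lemma \ref{rot}, placing in $G$ all factors whose forms vanish on $E$. In the Gram matrices below, the diagonal entries do not depend on $g$.

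Let $U$ be a line, so that $b_2$ is non-zero on $E_{b_1}$. By \eqref{move}, $[b_1',b_2]$ is not constant. Hence $E_0=\ker b_1'\cap\ker b_2$ is generically regular, and by symmetry so is $E_1=\ker b_1\cap\ker b_2'$. The exception in Lemma \ref{generic}(ii) would make $E_{b_1}=W^\perp$ totally isotropic. This is impossible, because $W^\perp$ contains the vector dual to $b_2$. So $b_1',b_1,b_2$ are independent, and by symmetry $b_1'$ is non-zero on $E_1$. Lemma \ref{blocks} applies.

Let $U$ be a plane, so that $E_{b_1}=U$. By \eqref{move},
\[[b_1,b_1']=[b_1,b_1]-2f(u)/(f(v)f(w))\]
is not constant, so $E_0=\ker b_1\cap\ker b_1'$ is generically regular. If $b_2|_E=0$, then Lemma \ref{term} applies. Otherwise $E_{b_2}=U$, and $E_1=\ker b_2\cap\ker b_2'$ is regular for the same reason. By Lemma \ref{generic}(ii), $b_2'$ is non-zero on $W$. Hence $b_1$ is not in the span of $b_2$ and $b_2'$, and Lemma \ref{blocks} applies again.
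\end{proof}

\section{Proof of Theorem \ref{thm1}}

By Lemma \ref{model} with $M=1$ and $g=1$, the formula \eqref{HL} holds with $\Lambda^\sharp$ in place of $\Lambda$. We replace $\Lambda$ by $\Lambda^\sharp$ one variable at a time. If the theorem is false then, after renumbering,
\[\Big|\sum_{f(x)=t}h_1(x_1)\cdots h_n(x_n)\Big|\ge X^{n-2}L^{-K-n}\]
for arbitrarily large $X$ and suitable $t$, where the $h_i$ are weights on $[1,X]\cap\Z$ and $h_1=(\Lambda-\Lambda^\sharp)/L$. We show that $h_1$ is structured, contrary to Lemma \ref{leng}.

If the first row of $A$ is zero, the sum is $O(X^{n-3}|\sum h_1|)$ by Lemma \ref{equi}, and Lemma \ref{vN} applies. Otherwise extend the first row to a set of rows forming a basis of the row space. If $\rank(A)=5$, add one more non-zero row. Let $S$ be the resulting set of indices. The principal submatrix on $S$ has the same rank as $A$ and satisfies the hypothesis of Proposition \ref{six}. If $y$ denotes the other variables, then $f(x)=f_S(x_S+Ry)$, where $f_S$ is the restriction of $f$ and $R$ is a fixed rational matrix. Fixing $y$ by the pigeonhole principle, we find that $\prod_{i\in S}h_i(x_i-(Ry)_i)$ is biased for $f_S$. Proposition \ref{six} finishes the proof. \qed

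\section{Proof of Theorem \ref{thm2}}

By Theorem \ref{thm1}, and since absent variables can be summed separately, we may assume that $n=5$. Implied constants may now depend on $\eta$. By \eqref{dens}, every subproduct of $\prod_p\chi_p$ is $\asymp1$, and $\cB=[2\delta X,(1-\delta)X]^5$ has $\mu_\infty(\cB)\gg X^3$ for some $\delta\gg1$.

Let $\ba_r$ be the $r$th column of $A^{-1}$, so that $\ip{\ba_r}x=x_r$. Call a pair $\{i,j\}$ \emph{active} if $f$ is non-zero on $\operatorname{span}(\be_i,\be_j)$, and \emph{blocked} if this plane contains an isotropic $\ba_r$. We say that $f$ \emph{splits} if it is the sum of a ternary and a binary form in disjoint sets of variables.

\begin{lemma}\label{pair}
If every active pair is blocked, then $f$ splits.
\end{lemma}
\begin{proof}
Call $i$ a leaf if $\be_i$ is a multiple of an isotropic $\ba_r$. This means that $x_i$ occurs in $f$ only in one monomial $x_ix_r$, with $r\ne i$. Suppose that there is no leaf. Then at most five pairs are blocked, so at most one $a_{i,i}$ is non-zero. Also no pair with $a_{i,i}=a_{j,j}=0$ is active, as its only isotropic lines would be the two axes. So $A$ has a zero $4\times4$ block, which is impossible.

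We may thus assume that $x_1$ occurs only in $x_1x_2$. Then $\ba_2$ is a multiple of $\be_1$, and $\ba_1$ has non-zero second coordinate. The block of $A$ on $\{3,4,5\}$ is non-singular, so its three pairs are active. If none of $3,4,5$ is a leaf, these pairs are blocked by three different columns, which must be $\ba_3,\ba_4,\ba_5$. Then $f$ splits.

Otherwise we may write $f=2a_{1,2}x_1x_2+2a_{3,4}x_3x_4+q(x_2,x_4,x_5)$, with $a_{5,5}\ne0$ and $f(\ba_5)\ne0$. The active pairs $\{2,5\}$ and $\{4,5\}$ can only be blocked by $\ba_1$ and $\ba_3$, and these then lie in the kernel of $q$. So $q=a_{5,5}(x_5+\alpha x_2+\beta x_4)^2$. If $\alpha\beta\ne0$, the pair $\{2,4\}$ is active and not blocked. Hence $\alpha\beta=0$, and $f$ splits.
\end{proof}

\begin{lemma}\label{special}
After renumbering the variables, there are a residue class $\cC$ with $\mu(\cC)\ge\exp(-C(\log L)^2)$, a non-empty finite set $\cG$ of tame isometries satisfying the hypotheses of Lemma \ref{model}, and a tame $Z$, with the following property. The functional
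\[T(h_1,\ldots,h_5)=\frac1{|\cG|}\sum_{g\in\cG}\ \sum_{\substack{x\in\cB\cap\cC\\ f(x)=t}}\ \prod_{r=1}^5h_r((gx)_r)\]
is $O(L^{-6}\mu(\cC)X^3)$ for all weights $h_r$ on $[1,X]\cap\Z$ with $\|h_1\|_U\le1/Z$.
\end{lemma}
\begin{proof}
If $f=f_1(x_1,x_2,x_3)+f_2(x_4,x_5)$, take $\cC=\Z^5$ and $\cG=\{1\}$, and use Lemma \ref{term}. By Lemma \ref{pair} we may otherwise assume that $\{1,2\}$ is active and not blocked. Let $\Pi=\operatorname{span}(\be_1,\be_2)$, and fix a primitive $v_0\in\Pi$ with $d=f(v_0)\ne0$. Fix a multiple $D$ of $2d\det A$ such that, for $p\nmid D$, no $\ba_r$ is congruent to a vector of $\Pi$ that is isotropic modulo $p$.

Let $2^k\asymp L^{12}$, and let $H$ be a large absolute power of $L$. By the sieve we can choose successively primitive vectors $v_1,\ldots,v_k\in\Pi$ with
\[v_i\equiv v_0\pmod{D^4},\qquad|v_i-Hv_0|\le H/L,\]
such that the $N_i=f(v_i)/d$ have no prime factor below $L^{20}$ and are prime to each other and to $\widetilde q$. Indeed, coprimality excludes only $O(L)$ large primes at each step. Put $g_i=\sigma_{v_0}\sigma_{v_i}$. The odd part of the Clifford algebra of $\Pi$ is $\Pi$ itself, so a product of three reflections in vectors of $\Pi$ is again such a reflection. Hence the $g_i$ commute. Let $\cG$ consist of the products of subsets of them. These $2^k$ elements are distinct, as their denominators show. Each is congruent to $1$ modulo $D$ and satisfies $\|g-1\|\ll k/L$.

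We choose $\cC$ modulo $M=D(N_1\cdots N_k)^2$. Modulo $D$ take a class of unit vectors of density $\gg1$. Now let $p^a\,\|\,N_i$. On $v_i^\perp$, each $g\in\cG$ agrees with a $p$-integral isometry $g'$ preserving $\Pi$. The form $(g'x)_r$ is non-zero on $v_i^\perp$ modulo $p$, since otherwise $\ba_r$ would be proportional modulo $p$ to $g'v_i$. The restriction of $f$ to $v_i^\perp$ has rank $3$ modulo $p$. So $f=t$ has $\gg p^3$ non-singular points there, and only $O(2^kp^2)$ of them make some $(g'x)_r$ vanish. Lift one of the others to a solution in $v_i^\perp$ over $\Z_p$, and take its class modulo $p^{2a}$. This class has $\mu_p$-measure $p^{-8a}$. Thus $\mu(\cC)\gg M^{-4}$, and the hypotheses of Lemma \ref{model} hold.

The elements of $\cG$ fix $x_3,x_4,x_5$. Put $F(x)=h_1(x_1)h_2(x_2)$. By Cauchy's inequality and Lemma \ref{equi},
\[|T|^2\ll\mu(\cC)X^3\Big(2^{-k}\mu(\cC)X^3+\max_{g'\ne g''}\Big|\sum_{\substack{x\in\cB\cap\cC\\ f(x)=t}}F(g'x)\overline{F(g''x)}\Big|\Big).\]
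If the asserted bound fails, then $F\cdot\overline{F\circ g}$ is biased for some $g=g''g'^{-1}\ne1$. This $g$ is close to $1$. It is a product of two reflections in independent vectors of $\Pi$, so its fixed space is $\Pi^\perp$.

Clearly $x_2\circ g$ is not a multiple of $x_1$. If $x_1\circ g=sx_1$, then $g^{-1}\ba_1=s\ba_1$ with $s\ne\pm1$. This makes $\ba_1$ an isotropic vector of $\Pi$, which is excluded. So the product is led by $(h_1,x_1)$. The common kernel of its four forms is $U=\operatorname{span}(\be_3,\be_4,\be_5)\cap\Pi^\perp$. If $\dim U=3$, then $U$ is regular. If $\dim U=2$, then $f|_U\ne0$, since $U^\perp$ cannot contain $U\oplus\Pi$. By Proposition \ref{five}, $h_1$ is structured, which is impossible for a suitable tame $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We have $N_{f,t}(X)\ge T(\Lambda,\ldots,\Lambda)$, and $T(\Lambda^\sharp,\ldots,\Lambda^\sharp)\gg\mu(\cC)X^3$ by Lemma \ref{model}. So it suffices to show that these two values of $T$ differ by $o(\mu(\cC)X^3)$. By Lemmas \ref{leng} and \ref{special}, there is a tame $Q$ such that the first argument may be replaced by $\Lambda_Q$ in both. The difference is then a sum of four terms, each having $\Lambda_Q$ in the first place and $\Lambda-\Lambda^\sharp$ in one of the others.

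In $\Lambda_Q$ replace the sifting condition by an upper bound sieve of level $Q^s$, where $s=(\log L)^3$. By positivity, Lemma \ref{equi} and the fundamental lemma, the error is $O(L^5e^{-s}X^3)$, which is acceptable. The resulting function is an integral of additive characters with tame total mass. So if one of the four terms exceeded $\mu(\cC)X^3/L$, then a product $h_2(x_2)\cdots h_5(x_5)$ with one factor equal to $(\Lambda-\Lambda^\sharp)/L$ would be biased. This contradicts Proposition \ref{five} and Lemma \ref{leng}.
\end{proof}

\begin{proof}[Proof of the corollaries]
At a solution in $p$-adic units, the gradient $2Ax$ has valuation at most that of $2\det A$. By Hensel's lemma and \eqref{dens}, the absence of local obstructions therefore gives $\mathfrak S(f,t)\gg1$, uniformly in $t$. A non-singular positive real solution gives $\mathfrak I_{f,t}(X)\gg X^{n-2}$, for large $X$ in Corollary \ref{cor1} and for $X=C\sqrt t$ in Corollary \ref{cor2}. By the divisor bound, the solutions involving a proper prime power number at most $X^{n-5/2+o(1)}$. So Theorem \ref{thm2} yields $X^{n-2-o(1)}$ prime solutions, and Corollary \ref{cor2} follows.

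A proper subvariety of the quadric contains $O(X^{n-2-c})$ integer points of the box, by Lemma \ref{equi} with a prime modulus of size a small power of $X$. This gives the Zariski density in Corollary \ref{cor1}. Conversely, if there is an obstruction at $p$, then every prime solution has a coordinate equal to $p$.
\end{proof}

\end{document}
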